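\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bs}{\mathbf s}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rK}{\mathrm K}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tf}{\textsc{f}}
\newcommand{\go}{\omega}
\newcommand{\gb}{\beta}
\newcommand{\gl}{\lambda}
\newcommand{\gep}{\varepsilon}

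\begin{document}

\title[A single favorite path]{A single favorite path for the disordered generalized Poland--Scheraga model and for directed polymers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the generalized Poland--Scheraga model two strands can bind with an arbitrary shift, and in the homogeneous localized phase this shift fluctuates diffusively. We prove that independent random pair energies, however weak, lock the shift: two configurations sampled from the same Gibbs measure share a base pair within bounded distance of all but an arbitrarily small fraction of the chain. The proof also applies to directed polymers in random environment in dimension $1+d$, at every temperature if $d=1$ and at low temperature for every $d$. There it gives the favorite region conjecture, in time-averaged form, and the divergence of the fluctuations of the logarithm of the partition function. The disorder is assumed to be unbounded above, Gaussian for example. The key step shows that, because volume grows polynomially, the rate function for upper deviations of the free energy has zero slope at its minimum.
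\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{General overview}
In the Poland--Scheraga model of DNA a base can bind only to the base with the same index on the other strand. The generalized (gPS) model of \cite{GO,NG} drops this restriction. Giacomin and Khatib \cite{GK} solved its homogeneous version by treating it as a pinning model for a bivariate renewal. In the Cram\'er regime of the localized phase the base pairs $(i,j)$ then behave like a planar random walk with drift. The \emph{register} $j-i$ fluctuates on the scale $\sqrt N$ for strands of length $N$, and two independent configurations soon lose each other.

In \cite[\S 1.8]{GK} the authors ask what disorder does to this model, at the transition and also away from it, and for the second question they point to \cite{GT1}. Later work has concentrated on the transition \cite{BGK,BL,Le}. The present paper is about the localized phase.

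The theory of the localized phase of the original model (see \cite{GT1}, and \cite{GLZ} for recent developments) rests on the fact that two independent configurations in the same environment meet often. For the gPS model this is far from clear, since two distant registers may have almost the same free energy. With independent pair energies the model is a planar directed polymer, and the question becomes a basic open problem of that subject; see \cite{Co,Zy} for reviews.

For directed polymers in strong disorder, the law of the endpoint has macroscopic atoms \cite{CH,CSY}. Bates and Chatterjee \cite{BC1} proved that it is asymptotically purely atomic, and that for a positive fraction of the times most of its mass lies in a bounded window. For Gaussian disorder at low temperature, a typical path has a positive overlap with one of a bounded number of favorite paths \cite{BC2,Ba}. These results leave room for many competing regions far from one another, which is what happens on a tree \cite{DS}. The \emph{favorite region conjecture} states that there is only one. As far as we know, it has been proven only for exactly solvable planar models \cite{CN,DZ}.

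A related question is whether the fluctuations of the logarithm of the partition function diverge. In the plane there are logarithmic lower bounds \cite{Pi,Ch,BC3}. In higher dimension we know of no diverging lower bound at any temperature; see \cite{ADH} for the same problem in first-passage percolation. On a tree the fluctuations stay bounded.

We answer both questions, for the gPS model and for directed polymers, under the following assumption.

\medskip
\noindent\textbf{Assumption on the disorder.} The variables $\go_v$ are IID and centered, $\gl(s):=\log\bbE e^{s\go_v}<\infty$ for every $s\in\bbR$, and the support of their law is an interval unbounded above.

\subsection{The disordered gPS model}
As in \cite{GK}, let $K:\{2,3,\ldots\}\to(0,\infty)$ be regularly varying of index $-(1+\alpha)$, with $\alpha\ge1$ and $\sum_{i,j\ge1}K(i+j)=1$. A configuration $\tau$ is a sequence of base pairs $(i_1,j_1),\ldots,(i_r,j_r)=(N,M)$, strictly increasing in both coordinates. With $(i_0,j_0)=(0,0)$, $\gb>0$ and $h\in\bbR$, its weight is
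\[
\prod_{k=1}^r K(i_k-i_{k-1}+j_k-j_{k-1})\exp\big(h+\gb\go_{i_k,j_k}\big).
\]
We write $Z^c_{N,M}$ for the sum of the weights and $\bP_{N,M}$ for the Gibbs measure. By \cite[Th.~1.1]{BGK}, the limit $\tf_\gamma=\lim N^{-1}\bbE\log Z^c_{N,M}$ exists when $M\sim\gamma N$, and by superadditivity $\bbE\log Z^c_{N,M}\le N\tf_{M/N}$. The localized phase is the region where $\tf_1>0$.

We work in the quenched analog of the Cram\'er regime:
\begin{equation}\label{eq:C}
\text{there is }\ell\in(0,\infty)^2\text{ with }\tf_{\gamma'}\le\ell_1+\gamma'\ell_2\text{ for all }\gamma'>0,\text{ and equality at }\gamma'=\gamma .
\end{equation}
For $\gamma=1$ this holds in the whole localized phase, with $\ell_1=\ell_2=\tf_1/2$. Indeed, symmetry and superadditivity give $2\bbE\log Z^c_{N,M}\le\bbE\log Z^c_{N+M,N+M}\le(N+M)\tf_1$.

\begin{theorem}\label{th:gPS}
Let $\gb>0$ and $M\sim\gamma N$. Assume that $\gamma=1$ and $\tf_1>0$, or more generally that \eqref{eq:C} holds.
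\begin{enumerate}
\item For two independent configurations $\tau$ and $\tau'$ in the same environment,
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\frac1N\sum_{s=1}^{N+M}\bbE\,\bP_{N,M}^{\otimes2}\big(\tau\cap\tau'\text{ has no point with }s\le i+j\le s+R\big)=0 .
\]
\item We have $\lim_{N\to\infty}\sup_{x\in\bbR}\bbP\big(\log Z^c_{N,M}\in[x,x+1]\big)=0$.
\end{enumerate}
\end{theorem}

By (1), the environment selects one reference configuration, and a typical configuration leaves it only for excursions of length of order one.

\subsection{Directed polymers}
Let $X$ be the simple random walk on $\bbZ^d$. Let $\bP_n$ be the measure with density $Z_n^{-1}\exp(\gb\sum_{s=1}^n\go_{s,X_s})$ with respect to its law, and set $\tf=\lim_nn^{-1}\bbE\log Z_n=\sup_nn^{-1}\bbE\log Z_n$.

\begin{theorem}\label{th:DP}
Assume that $d=1$ and $\gb>0$, or that $d\ge2$ and $\gl(\gb)-\log(2d)>\tf$. Then:
\begin{enumerate}
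\item (One favorite path.)
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\frac1n\sum_{s=1}^n\bbE\,\bP_n^{\otimes2}\big(|X_s-X_s'|>R\big)=0 .
\]
\item (One favorite region for the endpoint.)
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\bbE\,\bP_n^{\otimes2}\big(|X_n-X_n'|>R\big)=0 .
\]
\item (Diverging fluctuations.) We have $\lim_n\sup_{x\in\bbR}\bbP(\log Z_n\in[x,x+1])=0$. In particular $\mathrm{Var}(\log Z_n)\to\infty$.
\end{enumerate}
\end{theorem}

The condition for $d\ge2$ holds for all large $\gb$. Indeed $\tf\le\gb(\gl(1)+\log 2d)$ for $\gb\ge1$, while $\gl(\gb)/\gb\to\infty$ because the disorder is unbounded above. Some condition is needed, since all three statements fail for $d\ge3$ and small $\gb$ \cite{Co}.

\subsection{Outline of the approach}
Say that a stretch of environment has \emph{price} $\kappa$ if it raises the logarithm of the partition function by a large amount $x$ and has probability $e^{-\kappa x}$. On a tree the price is bounded below. This forces exponentially many paths to lie within $x$ of the best one, and these paths produce the competing regions. Our proof has three steps.

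\begin{enumerate}
\item \emph{The price can be made arbitrarily small} (Theorem~\ref{th:price}). Plant a stretch of price $\kappa$ along the polymer, once in every time interval of length $e^{c\kappa x}$. If $c$ is small, such stretches hardly ever occur by chance in a box of that size, because volume grows polynomially. The planting time can then be read off the environment, and the freedom to choose it is a net gain of entropy. This lowers the price by a fixed factor, and we iterate.
\item \emph{Few paths are nearly optimal} (Lemma~\ref{th:count}). A path that loses $x$ becomes dominant if a cheap stretch is planted on it. Since the Gibbs measure has mass one, the number of such paths must be subexponential in $x$.
\item \emph{Ties are unlikely} (Proposition~\ref{th:AC}). By the second step, we can raise one suitably chosen weight on the polymer by a large amount while changing the law by a bounded factor. This moves the free energy, and it separates the polymer from every competitor that avoids it.
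\end{enumerate}

Several ideas come from earlier work. Rare stretches are central in \cite{GT2}. Polynomial volume growth is played against rare regions in \cite{Ju}, in weak disorder. Modifying the environment along an optimal path goes back to \cite{BK}, and bounding fluctuations from below by a perturbation of bounded cost is the method of \cite{Ch}. Proposition~\ref{th:SD} follows the fractional moment arguments of \cite{CV,La}. To our knowledge the iteration in the first step, and its use in the other two, are new.

\subsection{Open issues and perspectives}
Our results give no rate, and Theorem~\ref{th:DP}(2) is an average over the length. Unbounded disorder is used in an essential way in the third step. For $d\ge2$ we do not reach the whole strong disorder phase, because we need the annealed free energy to exceed the quenched one in every direction that the polymer may follow. For the gPS model we do not treat values of $\gamma$ for which \eqref{eq:C} might fail, nor disorder attached to the bases rather than to the pairs.

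\subsection{Organization of the paper}
Section~\ref{sec:frame} puts the two models in a common framework and sets up a coarse graining. Section~\ref{sec:price} contains the first step and Section~\ref{sec:AC} the other two. Theorems~\ref{th:gPS} and~\ref{th:DP} are proven in Section~\ref{sec:proofs}. Constants denoted by $C$ and $c$ may change from line to line. They never depend on the scales $n$, $L$, $T$ or $R$.

\section{A common framework and a coarse graining}\label{sec:frame}

\subsection{The framework}
Let $D\ge2$, let $t:\bbZ^D\to\bbZ$ be a linear form, which we call time, and let $\rK:\bbZ^D\to[0,\infty)$. We assume that there are $c_0,C_0>0$ such that
\begin{equation}\label{eq:K}
\rK(y)>0\quad\Longrightarrow\quad t(y)\ge1,\quad|y|\le C_0t(y),\quad\rK(y)\le C_0e^{-2c_0t(y)} .
\end{equation}
A path is a finite sequence whose increments lie in the support of $\rK$. From a given point, at most $Cn^D$ points can be reached within time $n$. We set
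\[
Z(a,b)=\sum_{\pi:\ \pi_0=a,\ \pi_r=b}\ \prod_{i=1}^r\rK(\pi_i-\pi_{i-1})\ \exp\Big(\gb\sum_{0<i<r}\go_{\pi_i}\Big),
\]
where $r$ is arbitrary. This depends only on the weights in the set $\Lambda(a,b)$ of interior points of the paths from $a$ to $b$. The times of these points lie strictly between $t(a)$ and $t(b)$. We assume the normalization
\begin{equation}\label{eq:N}
\bbE\log Z(0,y)\le0\quad\text{for every }y,
\end{equation}
and we call $y$ \emph{$\eta$-efficient} if $\bbE\log Z(0,y)\ge-\eta\,t(y)$.

Fix $n$ and a function $g:\{t=n\}\to[0,1]$ that is positive at some point reachable from $0$. To a path $\pi$ from $0$ to a point $y$ with $t(y)=n$ we assign the weight $w(\pi)$, equal to its term in $Z(0,y)$ times $e^{\gb\go_y}g(y)$. We write
\[
\cZ=\sum_\pi w(\pi),\qquad\mu(\pi)=w(\pi)/\cZ,\qquad\bbQ(\mathrm d\go,\pi)=\bbP(\mathrm d\go)\,\mu(\pi).
\]

The two models fit as follows.
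\begin{itemize}
\item For the gPS model, take $D=2$, $t(y)=y_1+y_2$, $\rK(y)=e^{h-\ell\cdot y}K(y_1+y_2)$ on $\bbN^2$, and $g=\ind_{\{(N,M)\}}$.
\item For the directed polymer, take $D=1+d$, $t(y)=y_1$, $\rK(1,e)=e^{-\tf}/(2d)$ for the unit vectors $e$ of $\bbZ^d$, and $g=1$.
\end{itemize}
In both cases \eqref{eq:K} and \eqref{eq:N} hold, $\mu$ is the Gibbs measure, and $\bbE\log\cZ=o(n)$.

We will use a standard concentration bound (cf.\ \cite{LW}). If $Y=\cZ$, or if $Y=Z(0,y)>0$ with $t(y)=n$, then
\begin{equation}\label{eq:M}
\bbE\big[Y^\theta\big]\le\exp\big(\theta\,\bbE\log Y+C\theta^2n\big)\qquad\text{for }|\theta|\le2 .
\end{equation}
To see this, reveal the layers $\{t=s\}$ in order. A path visits each layer at most once. Hence the ratio between $Y$ and its value with the weights of one layer set to zero is a convex combination of $1$ and of the variables $e^{\gb\go_v}$ of that layer, with coefficients independent of the layer. By convexity, its conditional moments of order $\pm3$ are bounded. So the martingale increments $\xi$ of $\log Y$ have conditionally bounded $\bbE e^{3|\xi|}$, which gives \eqref{eq:M}.

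\subsection{Good and fine indices}
Fix an integer $L\ge2$, a number $\eta\in(0,c_0]$, and $n\ge L$. Set $m=\lfloor n/L\rfloor$. For $0\le k\le m$, let $a_k$ be the first point of $\pi$ with $t(a_k)\ge kL$.

For $1\le k<m$, a pair of points $(a,b)$ is \emph{admissible} for $k$ if
\[
0\le t(a)-kL\le L/4,\qquad0\le t(b)-(k+1)L\le L/4,\qquad\bbE\log Z(a,b)\ge-\eta L .
\]
In that case $3L/4\le t(b-a)\le5L/4$ and $b-a$ is $2\eta$-efficient. The index $k$ is
\begin{itemize}
\item \emph{good} if $(a_k,a_{k+1})$ is admissible for $k$ and $\log Z(a_k,a_{k+1})\le\eta L$;
\item \emph{fine} if it is good and $|\go_{a_k}|\le\eta L$.
\end{itemize}
For a given path, the set of good indices does not depend on any of the weights $\go_{a_k}$. Let $\cB$ be the number of indices $1\le k<m$ that are not fine.

The \emph{skeleton} of $\pi$ is the sequence of distinct points among $a_0,\ldots,a_m$ and the final point. It cuts $\pi$ into at most $m+1$ \emph{pieces}. Since $\sum_{s\ge1}Cs^De^{-s/L}\le L^C$, there are at most $L^{Cm}$ skeletons.

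\begin{lemma}\label{th:reg}
With $\theta=L^{-1/2}$ and a constant $C$ that does not depend on $\eta$ or $g$,
\begin{equation}\label{eq:reg1}
\bbE\Big[\Big(\sum_\pi w(\pi)\,e^{\eta L\cB/10}\Big)^\theta\Big]\le L^{Cm} .
\end{equation}
Consequently
\begin{equation}\label{eq:reg2}
\frac{\bbE_\bbQ[\cB]}m\le\frac C\eta\Big(\frac{\log L}{\sqrt L}+\frac{|\bbE\log\cZ|}n\Big).
\end{equation}
\end{lemma}

\begin{proof}
A piece that starts at $a$, with $kL\le t(a)<(k+1)L$, stops at its first point $b$ whose time is at least $\min((k+1)L,n)$. Let $o\ge0$ be the overshoot of $t(b)$ over that time. We give the piece a charge $q$.
\begin{itemize}
\item If $o>L/4$, set $q=9o/L$. This is at least the number of indices $k'$ with $kL\le k'L\le t(b)$.
\item If $o\le L/4$, set $q=2$ when $\bbE\log Z(a,b)<-\eta L$, or $\log Z(a,b)>\eta L$, or $|\go_b|>\eta L$. Otherwise set $q=0$.
\end{itemize}
An index $k$ that is not fine is accounted for by the piece that ends at $a_k$ or by the piece that starts there. So $\cB$ is at most the total charge.

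Let $U(a,b)$ be the total weight of the pieces from $a$ to $b$, including the factor $e^{\gb\go_b}$. We claim that
\begin{equation}\label{eq:piece}
\sum_b\bbE\big[\big(U(a,b)\,e^{\eta Lq/10}\big)^\theta\big]\le L^C .
\end{equation}
By \eqref{eq:N} and \eqref{eq:M}, if $t(y)\le2L$ then $\bbE[Z(0,y)^{2\theta}]\le C$ and $\bbE[Z(0,y)^\theta]\le C\exp(\theta\,\bbE\log Z(0,y))$.

Suppose that $o\le L/4$. Then $U\le Z(a,b)e^{\gb\go_b}$, so $\bbE[U^\theta]\le C$. By Markov's inequality and the two bounds above, each of the three events that define $q=2$ contributes at most $Ce^{-\theta\eta L}$ to $\bbE[U^\theta]$. The term in \eqref{eq:piece} is therefore at most $C$, and there are at most $CL^D$ such terms.

Suppose that $o>L/4$. Decomposing according to the last step and using \eqref{eq:K} gives $\bbE[U^\theta]\le CL^De^{-2\theta c_0o}$. Since $\eta Lq/10\le c_0o$, these terms add up to at most $L^C$. This proves \eqref{eq:piece}.

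Distinct pieces use disjoint sets of layers. Thus \eqref{eq:reg1} follows from \eqref{eq:piece} and the subadditivity of $x\mapsto x^\theta$. By Jensen's inequality,
\[
\frac{\eta L}{10}\,\mu(\cB)\le\log\sum_\pi w(\pi)e^{\eta L\cB/10}-\log\cZ ,
\]
and by \eqref{eq:reg1} the first term on the right has mean at most $Cm\sqrt L\log L$. This gives \eqref{eq:reg2}.
\end{proof}

Markov's inequality and \eqref{eq:M} yield the following consequence.

\begin{corollary}\label{th:typ}
Fix $\eta$. Let $L$ be large enough, then $\eta'>0$ small enough, and then $n$ large enough. If $y$ is $\eta'$-efficient, $t(y)=n$ and $g=\ind_{\{y\}}$, then with probability at least $3/4$
\begin{equation}\label{eq:typ}
Z(0,y)\ge e^{-2\eta'n}\qquad\text{and}\qquad\mu(\cB\le m/20)\ge1/2 .
\end{equation}
\end{corollary}

\section{Upper deviations are cheap}\label{sec:price}

We consider two properties of the model.
\begin{itemize}
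\item For $\theta\in(0,1]$, $\mathrm M(\theta)$ holds if there are $c,\eta>0$ such that, for every $\eta$-efficient $y$ with $t(y)$ large,
\[
\bbE\big[Z(0,y)^\theta\big]\ge e^{c\,t(y)} .
\]
\item For $\kappa>0$, $\mathrm P(\kappa)$ holds if there are $\rho,\eta>0$ such that, for every $\eta$-efficient $y$ with $t(y)$ large,
\[
\bbP\big(\log Z(0,y)\ge\rho\,t(y)\big)\ge e^{-\kappa\rho\,t(y)} .
\]
\end{itemize}
Property $\mathrm M(1)$ is a strong disorder condition: it says that the annealed free energy exceeds the quenched one in all efficient directions. We check it for our two models in \S\ref{sec:SD}.

\begin{theorem}\label{th:price}
If $\mathrm M(1)$ holds, then $\mathrm P(\kappa)$ holds for every $\kappa>0$.
\end{theorem}

The theorem follows by iterating the next two lemmas, since $(1+\frac1{8D})(1-\frac1{4D})\le1-\frac1{8D}$.

\begin{lemma}\label{th:MP}
$\mathrm M(\theta)$ implies $\mathrm P\big((1+\frac1{8D})\theta\big)$.
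\end{lemma}

\begin{lemma}\label{th:PM}
If $\mathrm P(\kappa)$ holds and $\theta:=(1-\frac1{4D})\kappa\le1$, then $\mathrm M(\theta)$ holds.
\end{lemma}

\subsection{Proof of Lemma~\ref{th:MP}}
Let $c_1$ and $\eta_1$ be the constants in $\mathrm M(\theta)$, and let $y$ be $\eta_1$-efficient with $t(y)$ large. The event $\{\log Z(0,y)<c_1t(y)/2\}$ contributes at most $e^{c_1t(y)/2}$ to $\bbE[Z(0,y)^\theta]$. By \eqref{eq:N} and \eqref{eq:M} at $2\theta$, the event $\{\log Z(0,y)>C_1t(y)\}$ contributes at most $1$ if $C_1$ is large. Splitting the remaining range into unit intervals, we find a level $x=x(y)$ such that
\begin{equation}\label{eq:level}
c_1t(y)/2\le x\le C_1t(y),\qquad\bbP(\log Z(0,y)\ge x)\ge e^{-\theta x} .
\end{equation}
It remains to make $x(y)/t(y)$ independent of $y$. We do this by passing to a larger scale.

Set $\gep=1/(32D)$, $\rho=c_1/10$ and $\eta=\min(c_0,\eta_1/2,\gep c_1/3)$. For $L$ large, every admissible pair has a level $x\in[c_1L/3,2C_1L]$ as in \eqref{eq:level}, and $\eta L\le\gep x$.

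Let $y$ now be $\eta'$-efficient with $t(y)=n$. On the event \eqref{eq:typ}, some skeleton has at least $m/2$ good indices and carries a fraction at least $L^{-Cm}$ of $Z(0,y)$. There are at most $L^{Cm}$ choices for this skeleton and for its set of good indices. So one deterministic choice occurs with probability at least $L^{-Cm}$, and we fix it.

The levels $x_k$ of its good indices add up to at least $c_1n/7$. Hence we can select a set $I$ of good indices such that $x_I:=\sum_{k\in I}x_k$ satisfies
\[
(1+3\gep)\rho n\le x_I\le(1+3\gep)\rho n+2C_1L .
\]
Write the contribution to $Z(0,y)$ of the paths that visit $a_k$ and $a_{k+1}$ for all $k\in I$ as $V\prod_{k\in I}Z(a_k,a_{k+1})$. The factors in this expression are independent. By the definition of a good index,
\[
\bbP\big(\log V\ge-2\eta'n-Cm\log L-\gep x_I\big)\ge L^{-Cm} .
\]
Together with \eqref{eq:level}, this gives
\[
\bbP\big(\log Z(0,y)\ge(1-\gep)x_I-2\eta'n-Cm\log L\big)\ge L^{-Cm}e^{-\theta x_I} .
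\]
Take $L$ large, then $\eta'$ small, then $n$ large. The threshold on the left is then at least $\rho n$, and the right-hand side is at least $\exp(-(1+4\gep)\theta\rho n)$. \qed

\subsection{Proof of Lemma~\ref{th:PM}}
Let $\rho$ and $\eta_1$ be the constants in $\mathrm P(\kappa)$. Set $\eta=\min(c_0,\eta_1/2,\kappa\rho/(16D))$ and let $L$ be large.

Attach an independent uniform variable to each admissible pair $(a,b)$. Using it, define an event
\[
\cG(a,b)\subset\{\log Z(a,b)\ge\rho\,t(b-a)\}\qquad\text{with}\qquad\bbP(\cG(a,b))=e^{-\kappa\rho\,t(b-a)},
\]
which depends only on that variable and on the weights in $\Lambda(a,b)$. In this proof $\go$ includes the additional variables. Set
\begin{equation}\label{eq:W}
W=\big\lfloor e^{3\kappa\rho L/(4D)}\big\rfloor,\qquad\text{so that}\qquad W^D\,\bbP(\cG(a,b))\le1 .
\end{equation}

Let $y$ be $\eta'$-efficient with $t(y)=n$, and let $g=\ind_{\{y\}}$. Split the indices into $r=\lfloor(m-1)/W\rfloor$ groups of $W$ consecutive indices, discarding the rest, and put $r'=\lceil r/2\rceil$. A \emph{chain} $\bs$ is a possibly empty collection of triples $(k,a,b)$ with the following properties:
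\begin{itemize}
\item there is at most one triple in each group;
\item each pair $(a,b)$ is admissible for its index $k$;
\item the set $E_\bs$ of paths from $0$ to $y$ with $(a_k,a_{k+1})=(a,b)$ for every triple is not empty.
\end{itemize}
The chain is \emph{active} if all its events $\cG(a,b)$ occur. These events are independent. Let $\cN=\cN(\go)$ be the number of active chains.

\medskip\noindent\emph{Step 1: there are few active chains.}
Fix the set of groups used by a chain, and let $g_1,g_2,\ldots$ be the successive differences of their numbers, starting from $0$. Given the previous triples, the $i$-th one can be chosen in at most $C(g_iWL)^DL^D$ ways. Since $\prod_ig_i\le e^r$, \eqref{eq:W} gives $\bbE\,\cN\le L^{Cr}$. With Corollary~\ref{th:typ}, it follows that there is an event $\Omega_0$ of probability at least $1/2$ on which \eqref{eq:typ} holds and $\cN\le L^{Cr}$.

Given a chain $\bs$, let $\go^\bs$ be obtained from $\go$ by resampling the variables on which the events of $\bs$ depend, conditionally on these events. Then $\go^\bs$ has the law of the environment given that $\bs$ is active. In each group, the resampling affects the events of at most $L^C$ pairs. A chain that is active for $\go^\bs$ consists of affected pairs and of a chain that is active for $\go$. Therefore, on $\Omega_0$,
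\begin{equation}\label{eq:mult}
\cN(\go^\bs)\le(1+L^C)^r\,\cN(\go)\le L^{Cr'}\qquad\text{for every }\bs .
\end{equation}

\medskip\noindent\emph{Step 2: planting.}
Write the contribution to $Z(0,y)$ of the paths that visit all the points of $\bs$ as $V(\bs)\prod Z(a,b)$, the product being over the pairs of $\bs$. The factor $V(\bs)$ takes the same value at $\go$ and at $\go^\bs$.

Let $t(\bs)$ be the sum of $t(b-a)$ over the pairs of $\bs$. If $\bs$ is active, then $Z(0,y)\ge V(\bs)e^{\rho t(\bs)}$. Hence
\[
Z(0,y)^\theta\ge\frac1{\cN}\sum_{|\bs|=r'}\ind_{\{\bs\text{ active}\}}V(\bs)^\theta e^{\theta\rho t(\bs)} .
\]
Take expectations and use \eqref{eq:mult} and $t(\bs)\le5Lr'/4$:
\begin{equation}\label{eq:plant}
\begin{split}
\bbE\big[Z(0,y)^\theta\big]&\ge\sum_{|\bs|=r'}e^{-(\kappa-\theta)\rho t(\bs)}\,\bbE\Big[\frac{V(\bs)^\theta}{\cN(\go^\bs)}\Big]\\
&\ge L^{-Cr'}e^{-\frac54(\kappa-\theta)\rho Lr'}\,\bbE\Big[\ind_{\Omega_0}\sum_{|\bs|=r'}V(\bs)^\theta\Big].
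\end{split}
\end{equation}

\medskip\noindent\emph{Step 3: the entropy of the planting times.}
Call $\bs$ \emph{low} if $\log Z(a,b)\le\eta L$ for all its pairs. For a low chain of size $r'$ we have $V(\bs)\ge Z(0,y)\,\mu(E_\bs)\,e^{-\eta Lr'}$.

A path with $\cB\le m/20$ has at least $r'$ groups that each contain at least $W/2$ good indices. It therefore belongs to $E_\bs$ for at least $(W/2)^{r'}$ low chains of size $r'$. Since $\theta\le1$, we have $\mu(E_\bs)^\theta\ge\mu(E_\bs)$. So on $\Omega_0$
\[
\sum_{|\bs|=r'}V(\bs)^\theta\ge\tfrac12\,e^{-2\eta'n}e^{-\eta Lr'}(W/2)^{r'} .
\]
Insert this in \eqref{eq:plant} and recall that $\kappa-\theta=\kappa/(4D)$. For $L$ large,
\[
\begin{split}
\log\bbE\big[Z(0,y)^\theta\big]&\ge r'\Big(\frac{\kappa\rho L}D\Big(\frac34-\frac5{16}-\frac1{16}\Big)-C\log L\Big)-2\eta'n-\log4\\
&\ge\frac{\kappa\rho Lr'}{4D}-2\eta'n-\log4 .
\end{split}
\]
For $n$ large we have $r'\ge n/(3WL)$. Thus $\mathrm M(\theta)$ follows by taking $\eta'$ small. \qed

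\section{Anti-concentration}\label{sec:AC}

In this section we assume $\mathrm M(1)$. For $j\in\bbZ$ let $I_j=[j,j+1)$ and $p_j=\bbP(\go_v\in I_j)$. By our assumption on the disorder, if $p_j>0$ then $p_{j'}>0$ for all $j'\ge j$.

Fix an integer $S\ge1$. By Theorem~\ref{th:price}, $\mathrm P(\kappa)$ holds for $\kappa=1/(10\gb S)$. Let $\rho$ and $\eta_1$ be its constants, and set
\begin{equation}\label{eq:par}
\eta=\min\Big(c_0,\frac{\eta_1}2,\frac\rho8,\frac\rho{4\gb}\Big),\qquad j_*=\Big\lfloor\frac{\rho L}{2\gb}\Big\rfloor .
\end{equation}

\subsection{Counting nearly optimal paths}
A site with a large weight attracts the polymer. The next lemma says that this attraction is subexponential in the weight.

\begin{lemma}\label{th:count}
For $L$ large, for all $n$ and $g$, all $1\le k<m$ and all $j\le j_*+S$,
\[
\bbQ\big(k\text{ is good},\ \go_{a_k}\in I_j\big)\le p_j\,L^Ce^{\rho L/(8\gb S)} .
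\]
\end{lemma}

\begin{proof}
Fix a pair $(a,b)$ admissible for $k$, and let $\Lambda=\Lambda(a,b)\cup\{a\}$. Let $Y$ be the weight of the paths that avoid $\Lambda$, and let $U$ be the weight of the paths that visit both $a$ and $b$. Then $U=U_0\,e^{\gb\go_a}Z(a,b)$, and neither $U_0$ nor $Y$ depends on the weights in $\Lambda$. We may assume that $U_0>0$. Set $U_1=U_0e^{3\rho L/4}$.

For $L$ large we have $\gb(j+1)+\eta L\le3\rho L/4$. So if $\go_a\in I_j$ and $\log Z(a,b)\le\eta L$, then $U\le U_1$ and
\[
\mu(a_k=a,\ a_{k+1}=b)\le\frac U{U+Y}\le\frac{U_1}{U_1+Y} .
\]
On the other hand, consider the event $\cG=\{\go_a\ge0,\ \log Z(a,b)\ge3\rho L/4\}$. It depends only on the weights in $\Lambda$, and $\bbP(\cG)\ge c\,e^{-5\kappa\rho L/4}$ by $\mathrm P(\kappa)$. On $\cG$ we have $U\ge U_1$, and therefore
\[
\mu(\pi\text{ meets }\Lambda)=1-\frac Y{\cZ}\ge\frac U{U+Y}\ge\frac{U_1}{U_1+Y} .
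\]
By independence, these two bounds give
\[
\bbQ\big(a_k=a,\ a_{k+1}=b,\ k\text{ is good},\ \go_a\in I_j\big)\le p_j\,\bbE\Big[\frac{U_1}{U_1+Y}\Big]\le\frac{p_j}{\bbP(\cG)}\,\bbQ(\pi\text{ meets }\Lambda).
\]
Now sum over $(a,b)$. A path has at most $2L$ points with time in $[kL,(k+2)L)$, and each of them belongs to $\Lambda$ for at most $CL^{2D}$ pairs. Since $5\kappa/4=1/(8\gb S)$, the lemma follows.
\end{proof}

\subsection{Raising one weight on the path}
A \emph{window} is a set $\cW=\{k_0,\ldots,k_0+T-1\}\subset\{1,\ldots,m-1\}$. Its \emph{time span} is $[k_0L,(k_0+T)L)$. Let $\cF_\cW$ be the event that at least $T/2$ indices of $\cW$ are fine.

\begin{proposition}\label{th:AC}
There is $C_*$, depending only on $\gb$, with the following property. Let $S\ge1$ and let $\eta$ be as in \eqref{eq:par}. Let $L$ be large enough, and then $T$ large enough. Take any $n$, $g$ and window $\cW$. Let $G(\go,\pi)\in[-\infty,\infty)$ be a measurable function that, for each $\pi$, does not depend on the weights at the points of $\pi$ in the time span of $\cW$. Then $\Gamma=\log\cZ-G$ satisfies
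\[
\sup_{x\in\bbR}\bbQ\big(\Gamma\in[x,x+1],\ \cF_\cW\big)\le\frac{C_*}S .
\]
\end{proposition}

\begin{proof}
Let $J$ be the set of $j\in[-\eta L-1,j_*]$ with $p_j>0$. Define
\[
\phi=\sum_{j\in J}\frac{e^{-j/S}}{p_j}\ind_{I_j},\qquad\tilde\phi=\sum_{j=j_*+1}^{j_*+S}\frac{e^{-j/S}}{p_j}\ind_{I_j} .
\]
Let $\Sigma$ and $\tilde\Sigma$ be the sums of $\phi(\go_{a_k})$ and of $\tilde\phi(\go_{a_k})$ over the good indices $k\in\cW$.

On $\cF_\cW$ we have $\Sigma\ge\sigma:=\frac T2e^{-\eta L/S}$. By Lemma~\ref{th:count} and \eqref{eq:par}, for $L$ large,
\begin{equation}\label{eq:tilde}
\bbE_\bbQ\big[\tilde\Sigma\big]\le TS\,L^Ce^{-j_*/S}e^{\rho L/(8\gb S)}\le\sigma .
\end{equation}
We take $T$ so large that $\sup\phi\le\sigma$. It suffices to bound the probability of $\cE=\{\Gamma\in[x,x+1],\ \Sigma\ge\sigma\}$, which we write as
\begin{equation}\label{eq:start}
\bbQ(\cE)=\sum_\pi\sum_{k\in\cW}\bbE\Big[\ind_{\{k\text{ good}\}}\,\phi(\go_{a_k})\,\frac{\mu(\pi)\ind_\cE}\Sigma\Big].
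\end{equation}

Fix $\pi$, $k$, and all the weights except the one at $a_k$. This determines the set of good indices. Assume that $k$ is good, so that $G$ is determined too. Let $j\in J$ and $1\le s\le S$. We compare a value $z\in I_j$ of $\go_{a_k}$ for which $\cE$ holds with an arbitrary value $z'\in I_{j+s}$. Primes denote quantities evaluated at $z'$.

First, $\Sigma'\le\Sigma+\sup\phi\le2\Sigma$, so $\Sigma\ge\max(\sigma,\Sigma'/2)$. Second, we have $0\le s-1\le z'-z\le s+1$ and
\[
0\le\Gamma'-\Gamma=\log\frac{\cZ'}{\cZ}\le\gb(z'-z),\qquad\mu(\pi)=\mu'(\pi)\,e^{\Gamma'-\Gamma-\gb(z'-z)} .
\]
Set $\psi(u)=e^{u+\gb}\ind_{\{u\le1+\gb\}}$. Since $\Gamma\in[x,x+1]$, we obtain
\[
\frac{\mu(\pi)\ind_\cE}\Sigma\le\frac{\mu'(\pi)\,\psi(\Gamma'-x-\gb s)}{\max(\sigma,\Sigma'/2)} .
\]
This inequality is trivial when $\cE$ fails at $z$, so it holds for all $z\in I_j$ and $z'\in I_{j+s}$. Average the left-hand side over $z$ with the law $\bbP(\,\cdot\mid I_j)$, and the right-hand side over $z'$ with the law $\bbP(\,\cdot\mid I_{j+s})$. Then multiply by $e^{-j/S}\le e\cdot e^{-(j+s)/S}$ and sum over $j\in J$. Returning to \eqref{eq:start}, we get
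\[
\bbQ(\cE)\le e\,\bbE_\bbQ\Big[\psi(\Gamma-x-\gb s)\,\frac{\Sigma+\tilde\Sigma}{\max(\sigma,\Sigma/2)}\Big].
\]
Finally, sum over $s=1,\ldots,S$. For every $u$ we have $\sum_s\psi(u-\gb s)\le C_\psi:=e^{1+2\gb}/(1-e^{-\gb})$. By \eqref{eq:tilde},
\[
S\,\bbQ(\cE)\le e\,C_\psi\big(2+\bbE_\bbQ[\tilde\Sigma]/\sigma\big)\le3e\,C_\psi .\qedhere
\]
\end{proof}

\begin{corollary}\label{th:meet}
In the setting of Proposition~\ref{th:AC},
\[
\bbE\,\mu^{\otimes2}\big(\pi\cap\pi'\text{ has no point in the time span of }\cW\big)\le\frac{2C_*}S+\bbQ(\cF_\cW^c).
\]
\end{corollary}

\begin{proof}
Let $e^{G(\go,\pi)}$ be the weight of the paths that avoid all the points of $\pi$ in the time span of $\cW$. Then $G$ satisfies the hypothesis of Proposition~\ref{th:AC}, $\Gamma\ge0$, and the left-hand side equals $\bbE_\bbQ[e^{-\Gamma}]$. Apply the proposition with $x=0,1,2,\ldots$ and use $\sum_{x\ge0}e^{-x}\le2$.
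\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The strong disorder condition}\label{sec:SD}

\begin{proposition}\label{th:SD}
Under the assumptions of Theorem~\ref{th:gPS} or of Theorem~\ref{th:DP}, $\mathrm M(1)$ holds.
\end{proposition}

\begin{proof}
For the directed polymer with $d\ge2$, a single path gives
\[
\log\bbE Z(0,y)\ge(\gl(\gb)-\log2d-\tf)\,t(y)-\gl(\gb)
\]
for every reachable $y$, and this is enough.

In the other two cases $D=2$. Let $\cU$ be the set of $u\in\bbR^2$ for which $\rK_u(y):=e^{\gl(\gb)-u\cdot y}\rK(y)$ has total mass at most one. For $\eta'$ small, uniformly over $\eta'$-efficient $y$,
\begin{equation}\label{eq:cramer}
\log\bbE Z(0,y)=\inf_{u\in\cU}u\cdot y+o(t(y)).
\end{equation}
For the directed polymer this is Stirling's formula. For the gPS model it follows from \cite[Prop.~2.2 and~3.1]{GK}. These state that the homogeneous free energy with pinning parameter $h'>0$ equals
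\[
\min\Big\{v_1+\gamma v_2:\ \sum_{i,j\ge1}e^{h'-v_1i-v_2j}K(i+j)\le1\Big\},
\]
and that the convergence is uniform for $\gamma$ in compact subsets of $(0,\infty)$. We apply this with $h'=h+\gl(\gb)$, which is positive in the localized phase. The ratio $y_2/y_1$ stays in a compact set, because by Corollary~\ref{th:typ} some path to $y$ has at least $c\,t(y)$ points.

It remains to show that $u\cdot y\ge cn$ for all $u\in\cU$ and all $\eta'$-efficient $y$ with $n=t(y)$ large. Take $g=\ind_{\{y\}}$ and a large integer $T$, and cut the paths into pieces at the scale $T$. Call a piece \emph{regular} if it has at least $T^{0.99}$ interior points and all its steps take time at most $R:=T^{0.7}$.

\medskip\noindent\emph{Many pieces are regular.}
Apply \eqref{eq:reg2} with $\eta=c_0$ and $L=\lfloor R/2\rfloor$. Each step longer than $R$ produces its own index that is not good. So the mean number of these steps is at most $Cn(T^{-1.05}\log T+\eta')$. Apply \eqref{eq:reg2} again with $L=\lfloor T^{0.005}\rfloor$. Each good index gives a point of the path. So, on average, all but a small fraction of the time intervals $[iT,(i+1)T)$ contain at least $T^{0.99}+1$ points.

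Let $\cZ^*$ be the weight of the paths with at least $n/(2T)$ regular pieces. For $T$ large, then $\eta'$ small, then $n$ large, we obtain
\begin{equation}\label{eq:Zstar}
\bbP\big(\cZ^*\ge e^{-3\eta'n}\big)\ge1/2 .
\end{equation}

\medskip\noindent\emph{Regular pieces are costly.}
Multiply the weight of each piece from $a$ to $b$, which includes $e^{\gb\go_b}$, by $e^{-u\cdot(b-a)}$. The expected total weight of these pieces is then at most one, since $\rK_u$ is a sub-probability. Let $U$ be the total weight of the regular ones. We claim that, uniformly in $a$, $b$ and $u$,
\begin{equation}\label{eq:frac}
\bbE\big[U^{1/2}\big]\le\exp(-cT^{0.06}).
\end{equation}

Choose $\nu$ such that $\xi(z)=z_2-\nu t(z)$ satisfies $\sum_{t(z)\le R}\rK_u(z)\xi(z)=0$. By \eqref{eq:K}, $|\nu|\le C$. For every step $z$ with $t(z)\le R$, and for $|s|\le c/R$, we have $\exp(s\xi(z)-Cs^2R\,t(z))\le1+s\xi(z)$. Hence the product of the left-hand sides along the walk with kernel $\rK_u$, killed at its first step longer than $R$, is a supermartingale. Taking $s=\pm cT^{-0.8}$, we see that the regular pieces that leave the tube
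\[
\{z:\ 0<t(z-a)\le2T,\ |\xi(z-a)|\le T^{0.9}\}
\]
have expected weight at most $\exp(-cT^{0.1})$.

Let $U'$ be the weight of the regular pieces that stay in the tube. The tube has at most $CT^{1.9}$ sites. Let $A$ be the event that the sum of $\go$ over the tube exceeds $T^{0.98}$. By Bernstein's inequality, $\bbP(A)\le\exp(-cT^{0.06})$. If the weights on a regular piece are tilted by $e^{\gb\go-\gl(\gb)}$, the mean of this sum becomes at least $\gl'(\gb)T^{0.99}$. Bernstein's inequality then gives $\bbE[U';A^c]\le\exp(-cT^{0.06})$. Now \eqref{eq:frac} follows from
\[
\bbE\big[U^{1/2}\big]\le\bbE[U-U']^{1/2}+\big(\bbP(A)\,\bbE[U']\big)^{1/2}+\bbE[U';A^c]^{1/2} .
\]

\medskip\noindent\emph{Conclusion.}
Sum over the skeletons and over the set of regular pieces, and use the independence of the pieces. For $T$ large,
\[
\bbE\big[(e^{-u\cdot y}\cZ^*)^{1/2}\big]\le T^{Cn/T}\exp\Big(-cT^{0.06}\frac n{2T}\Big)\le e^{-n/T} .
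\]
With \eqref{eq:Zstar} this gives $u\cdot y\ge n/T$ for $\eta'$ small and $n$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{th:gPS} and of parts (1) and (3) of Theorem~\ref{th:DP}}
Fix $\delta>0$ and an integer $S\ge C_*/\delta$, and let $\eta$ be as in \eqref{eq:par}. Choose $L$ large enough for Proposition~\ref{th:AC} and such that $C\log L/(\eta\sqrt L)\le\delta/2$ in \eqref{eq:reg2}. Then choose $T$ as in Proposition~\ref{th:AC}.

Split the indices into consecutive disjoint windows. Since $\bbE\log\cZ=o(n)$, \eqref{eq:reg2} shows that for $n$ large the average of $\bbQ(\cF_\cW^c)$ over these windows is at most $3\delta$.

By Corollary~\ref{th:meet}, the average over the windows of the probability that two independent paths have no common point in the time span is at most $5\delta$. Apart from a bounded number of values of $s\le n$, the interval $[s,s+2TL]$ contains the time span of a window, and each window is the first such window for at most $TL$ values of $s$. This proves Theorem~\ref{th:gPS}(1). It also proves Theorem~\ref{th:DP}(1), because two walks that meet in $[s,s+2TL]$ are within distance $4TL$ at time $s$.

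Next, pick one window with $\bbQ(\cF_\cW^c)\le3\delta$ and apply Proposition~\ref{th:AC} with $G=0$. This gives $\sup_x\bbP(\log\cZ\in[x,x+1])\le4\delta$ for $n$ large, which proves Theorem~\ref{th:gPS}(2) and Theorem~\ref{th:DP}(3). \qed

\subsection{Proof of part (2) of Theorem~\ref{th:DP}}
We must show that the \emph{last} window is usually in $\cF_\cW$, which does not follow from \eqref{eq:reg2}. Write $\cZ_n=e^{-\tf n}Z_n$, and let $\nu_n$ be the law of the endpoint under $\bP_n$.

We first recall a standard bound on the rate of convergence (cf.\ \cite{AZ}). Cut a long path into blocks of duration $R\ge2$, and use subadditivity and \eqref{eq:M} with $\theta=R^{-1/2}$. This gives
\[
0\le\frac1\theta\log\sum_{t(y)=R}\bbE\big[(Z(0,y)e^{\gb\go_y})^\theta\big]\le\max_{t(y)=R}\bbE\log Z(0,y)+C\sqrt R\log R .
\]
Hence, for every $\eta>0$ and all large $R$, there is an $\eta$-efficient $y$ with $t(y)=R$. Moreover $-CR^{2/3}\le\bbE\log\cZ_R\le0$, and by \eqref{eq:M} also $\bbE|\log\cZ_R|\le CR^{2/3}$.

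Set
\[
\Delta_{n,R}=\log\frac{\cZ_{n+R}}{\cZ_n}=\log\sum_a\nu_n(a)\,\cZ_R^a ,
\]
where the $\cZ^a_R$ are translated copies of $\cZ_R$, independent of $\nu_n$. By Jensen's inequality, the negative part of $\Delta_{n,R}$ has mean at most $CR^{2/3}$. By telescoping, $\sum_{n\le N}\bbE\Delta_{n,R}\le CR^{5/3}$. So for $R\le N$
\begin{equation}\label{eq:Delta}
\bbE\big[\Delta_{n,R}^-\big]\le CR^{2/3},\qquad\frac1N\sum_{n=1}^N\bbE\big[\Delta_{n,R}^+\big]\le CR^{2/3} .
\end{equation}

\begin{lemma}\label{th:tight}
For every $\theta\in(0,1)$,
\[
\lim_{A\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\bbP\Big(\sum_a\nu_n(a)^\theta>A\Big)=0 .
\]
\end{lemma}

\begin{proof}
Let $\cN_n(x)$ be the number of sites $a$ with $\nu_n(a)\ge e^{-x}$. Let $\rho$ be the constant in $\mathrm P(\theta/16)$. For $x$ large, set $R=\lceil2x/\rho\rceil$ and take an efficient $y$ with $t(y)=R$. For each site $a$ at time $n$, the event
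\[
\{\log Z(a,a+y)\ge2x,\ \go_{a+y}\ge0\}
\]
has probability at least $c\,e^{-\theta x/8}$ and is independent of $\nu_n$. These events are mutually independent for sites at pairwise distances greater than $2R$.

Suppose that $\cN_n(x)>e^{\theta x/4}$. Then at least $cR^{-d}e^{\theta x/4}$ of the counted sites are at such distances. So with conditional probability at least $1/2$ one of their events occurs, and in that case $\Delta_{n,R}\ge x$. By \eqref{eq:Delta}, whenever $R\le N$,
\[
\frac1N\sum_{n=1}^N\bbP\big(\cN_n(x)>e^{\theta x/4}\big)\le Cx^{-1/3} .
\]
For $x\ge C\log N$ the left-hand side vanishes, since $\cN_n(x)\le(2N+1)^d$. Sum the bound over $x=2^i$, $i\ge i_0$. Outside events of average probability at most $C2^{-i_0/3}$, we have $\cN_n(2^i)\le e^{\theta2^i/4}$ for all $i\ge i_0$. In that case
\[
\sum_a\nu_n(a)^\theta\le e^{\theta2^{i_0}/4}+\sum_{i\ge i_0}e^{\theta2^i/2}e^{-\theta2^i},
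\]
which is a finite constant.
\end{proof}

Fix $\delta>0$, and choose $S$ and $\eta$ as in the previous subsection. Let $L$ be large and $\theta=L^{-1/2}$. For $n\ge(T+2)L$, consider the last window $\cW=\{m-T,\ldots,m-1\}$. Put $n_0=(m-T-1)L$ and $R=n-n_0$, so that $(T+1)L\le R<(T+2)L$.

Let $Y^a$ be the contribution to $\cZ^a_R$, for $a$ at time $n_0$, of the paths for which $\cF_\cW$ fails. It is independent of $\nu_{n_0}$. By \eqref{eq:reg1}, for $L$ large,
\[
\bbE\big[(Y^a)^\theta\big]\le L^{C(T+1)}e^{-\theta\eta LT/20}\le e^{-T} .
\]
We have $\mu(\cF_\cW^c)=e^{-\Delta_{n_0,R}}\sum_a\nu_{n_0}(a)Y^a$ and $\mu(\cF^c_\cW)\le\mu(\cF^c_\cW)^\theta$. Therefore
\[
\bbQ(\cF_\cW^c)\le\bbP\Big(\sum_a\nu_{n_0}(a)^\theta>A\Big)+\bbP\big(\Delta_{n_0,R}<-R^{3/4}\big)+A\,e^{\theta R^{3/4}-T} .
\]
Each value of $n_0$ arises from at most $L$ values of $n$. By Lemma~\ref{th:tight}, we can therefore choose $A$, independently of $T$, so that the average of the first term over $n\le N$ is at most $\delta$ for $N$ large. By \eqref{eq:Delta} the second term is at most $CR^{-1/12}$. So the last two terms add up to at most $\delta$ when $T$ is large.

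By Corollary~\ref{th:meet}, the average over $n\le N$ of the probability that two independent paths do not meet in the time span of $\cW$ is at most $5\delta$ for $N$ large. If they do meet, then $|X_n-X_n'|\le2(T+1)L$. This completes the proof. \qed

\end{document}
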